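\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\kk}{\mathbf k}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\epsilon}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cal}{Cal}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}
\title{Special Lagrangian currents for the Dirichlet and geodesic problems in all branches}
\author{Claude}
\date{Autonomous unpublished manuscript}
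\maketitle

\begin{abstract}
Viscosity solutions of the special Lagrangian equation exist in every branch, but their gradient graphs need not be special Lagrangian. We solve the Dirichlet problem on a uniformly convex domain by a special Lagrangian current, in every dimension and every branch. The current depends continuously on the data and is the classical solution when there is one. We also join any two positive Lagrangians in the Hamiltonian isotopy class of a uniformly positive graph in $\C^n$ by a weak geodesic, given through its Legendre transform. This is a family of special Lagrangian currents with boundary on the two Lagrangians, and its energy is at most that of any path between them. The main tool is a minimum principle for multivalued potentials.
\end{abstract}

\section{Introduction}

Let $u$ be a smooth function on a domain in $\R^n$, and let $L_u=\{x+i\nabla u(x)\}\subset\C^n$. The form $\Omega=dz_1\wedge\dots\wedge dz_n$ restricts on $L_u$ to $e^{i\theta_u}$ times the volume form, where
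$$
\theta_u=\operatorname{tr}\arctan\nabla^2u .
$$
When $\theta_u$ is a constant $c$, the graph is calibrated by $\Re(e^{-ic}\Omega)$ \cite{HL82}. The basic existence result for this equation is the following.

\begin{theorem}[Harvey--Lawson \cite{HL}]
Let $D\subset\R^n$ be a smooth, bounded, uniformly convex domain, and let $|c|<n\pi/2$. Every continuous function on $\partial D$ is the boundary value of a unique continuous viscosity solution of $\theta_u=c$.
\end{theorem}

For $|c|\ge(n-2)\pi/2$ the solution is analytic in $D$ \cite{CNS,WY}. In the remaining range it can be singular \cite{NV}, and Mooney--Savin showed that its gradient graph can fail to be minimal \cite{MS}. Thus the viscosity solution does not in general produce a special Lagrangian. Minimizing area does not produce one either, since the minimizer need not be Lagrangian.

The same difficulty affects Solomon's program for the space of positive Lagrangians \cite{So}, which rests on the existence of geodesics. Rubinstein--Solomon solved the geodesic equation for graphs in the viscosity sense, but could give the solution a length only in the outermost branches \cite{RS}. In the top branch, Darvas--Rubinstein proved a minimum principle and deduced that the Legendre transform of the geodesic is a family of solutions of obstacle problems \cite{DR}; see also \cite{PR}. Solomon--Yuval showed that a smooth geodesic, graphical or not, gives a family of special Lagrangian cylinders with boundary on its endpoints. They constructed such families near intersection points and by perturbation, and asked when they can be continued \cite{SY1,SY2}. Continuation through singularities is also the main conjectural step in the work of Kapota--Solomon, who establish it on the two-torus \cite{KaSo}.

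We solve both problems in the class of currents. Call a current \emph{special Lagrangian of phase $c$} if it is integer rectifiable and calibrated by $\Re(e^{-ic}\Omega)$. Such a current minimizes mass, and in the interior it is analytic outside a closed set of codimension two \cite{Al}.

\begin{itemize}
\item Theorem \ref{dirichlet} solves the Dirichlet problem by a special Lagrangian current, for all smooth boundary data and all $|c|<n\pi/2$. The solution operator is continuous and extends the classical one.
\item Theorem \ref{geodesic} takes any two positive Lagrangians in the compactly supported Hamiltonian isotopy class of a uniformly positive graph. It constructs a complete family of special Lagrangian currents between them, and proves that the energy of this family is a lower bound for the energy of every path. The endpoints need not be graphs, close, or transverse.
\end{itemize}

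The ambient space is always flat $\C^n$. We make no uniqueness claim among all currents. In the second theorem we construct the Legendre transform of the geodesic and not its time slices, and we do not prove that the lower bound is attained.

The idea is to let potentials be multivalued. Following Tamarkin \cite{Ta}, we replace $u$ by the constant sheaf on its epigraph. The infimum over one variable then becomes a direct image, which makes sense with no convexity assumption. Darvas--Rubinstein deduce a phase bound for the infimum from a phase bound for the function. We go the other way, and use the direct images to \emph{construct} a notion of phase for sheaves by induction on $n$. Obstacle problems become truncations for a family of t-structures.

The expectation that such t-structures govern special Lagrangians is due to Thomas--Yau, Bridgeland and Joyce \cite{Br,Jo}. Y.~Li proposed a formulation with currents \cite{YLi}, and Haiden--Katzarkov--Kontsevich--Pandit a conjectural one with sheaves \cite{HKKP}. Our induction is modeled on the algebraic constructions of Abramovich--Polishchuk and Liu \cite{AP,Liu}, and on C.~Li's use of t-structures with one real charge \cite{CLi}.

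Section \ref{sec:prelim} sets up the language of sheaves. Section \ref{sec:min} proves the minimum principle, and Section \ref{sec:cur} passes from sheaves to currents. The two applications are in Sections \ref{sec:dir} and \ref{sec:geo}.

\section{Sheaves as multivalued potentials}\label{sec:prelim}

\subsection{Sheaves and their limits}

Fix a field $\kk$. A \emph{sheaf} is an object $F$ of the derived $\infty$-category of sheaves of $\kk$-vector spaces on $\R^n_x\times\R_t$ whose microsupport $SS(F)$ lies in $\{\sigma\ge0\}$. Here $(\xi,\sigma)$ is dual to $(x,t)$ \cite{KS}. We write $\supp F\subset\C^n$ for the closure of the set of points $x-i\xi/\sigma$ coming from $SS(F)\cap\{\sigma>0\}$.

Let $F+h$ be the image of $F$ under the shear $(x,t)\mapsto(x,t+h(x))$. For a constant $a$ we write $F(a)$ instead. There are natural morphisms $T^\eps:F\to F(\eps)$ for $\eps\ge0$, and we put $F/\eps=\cone T^\eps$.

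A function $u$ gives the sheaf $\kk_u=\kk_{\{t\ge u\}}$, with support $L_u$. Two functions $u\le v$ give the \emph{lens}
$$
E(u,v)=\kk_{\{u\le t<v\}}=\fib(\kk_u\to\kk_v).
$$
Let $F_w$ be the restriction of $F$ to $x_n=w$, and let $p$ be the projection forgetting $x_n$. If $u$ is strongly convex, respectively strongly concave, in $x_n$, then
\begin{equation}\label{minmax}
p_!\kk_u=\kk_{\min_{x_n}u},\qquad\text{respectively}\qquad p_!\kk_u=\kk_{\max_{x_n}u}[-1].
\end{equation}

Let $\cC_n$ be the triangulated category of cohomologically bounded sheaves such that:
\begin{enumerate}
\item[(1)] for some $R$, $F$ vanishes over $|x|>R$ and $SS(F)\subset\{|\xi|\le R\sigma\}$;
\item[(2)] for each $x$ and $\eps>0$, the rank of $T^\eps$ on $H^*F_{(x,t)}$ is integrable in $t$.
\end{enumerate}
By (1) and \cite[Proposition 5.2.3]{KS}, $F$ is a persistence module for the order defined by a cone around the $t$-axis. Hence the rank in (2) is a bounded, compactly supported function of $(x,t)$, and $F$ is killed by some $T^\eps$.

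A morphism $f:F\to G$ is an \emph{$\eps$-isomorphism} if there is $g:G\to F(\eps)$ with both composites equal to $T^\eps$. Its cone is then killed by $T^{2\eps}$. Conversely, a morphism whose cone is killed by $T^\eps$ is a $2\eps$-isomorphism. We say that $F_k$ \emph{converges} to $F$ if there are $\eps_k$-isomorphisms $F_k(-a_k)\to F$ with $a_k,\eps_k\to0$. We use three standard facts; see \cite{AI2,GV}.
\begin{enumerate}
\item[(L1)] $F=\operatorname{colim}_{\eps\downarrow0}F(-\eps)$. So if the groups $\Hom(E(a)[j],F)$, $a\in\R$, $j\ge0$, are killed by every $T^\eps$, they vanish.
\item[(L2)] A direct or inverse sequence whose maps beyond the $k$-th term are $\eps_k$-isomorphisms, $\eps_k\to0$, converges to its colimit or limit. A convergent sequence becomes such a direct sequence after passing to a subsequence and translating. Limits inherit (2), and uniform bounds on degrees and microsupports.
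\item[(L3)] If $\Hom(E,F)=0$ for all $E\in\cC_n$ supported in an open set $U$, then $\supp F\cap U=\emptyset$ \cite[\S3]{GV}.
\end{enumerate}
Every $F\in\cC_n$ is a limit of compactly supported constructible objects, with uniform bounds on $R$ and on the degrees. For a sheaf in one degree, take the image of $T^\eps$ and sample it on a fine lattice adapted to a simplicial cone. The general case follows by taking cones.

\subsection{Hamiltonian flows}

Let $H$ be a time-dependent Hamiltonian on $\C^n$, constant outside a compact set. Its flow $\phi^s_H$ is quantized by equivalences $\Phi^s_H$ of the category of sheaves, and we put $\Phi_H=\Phi^1_H$. They have the following properties \cite{GKS,AI1,Ku}.
\begin{enumerate}
\item[(H1)] They commute with $T^\eps$ and move supports by the flow. They are compatible with composition and homotopy of isotopies, and with restriction to a value of a parameter. They move $\kk_u$ and $E(u,v)$ by $\partial_su=H(x,\nabla u)$, as long as the graphs involved remain graphs.
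\item[(H2)] For $H\le H'$ there are natural continuation maps $\Phi_H\to\Phi_{H'}$, compatible with composition, and equal to $T^a$ when $H'=H+a$. They are invertible on $F$ if $H=H'$ near the trajectory of $\supp F$.
\end{enumerate}
So on $\cC_n$ we may use any $H$ with complete flow, and $\Phi_HF$ is continuous in $H$ for the uniform norm. In particular Trotter's product formula holds. Translations of $\C^n$ act, and so does the universal cover $\widetilde{Sp}$ of the linear symplectic group. The flow of $h(x)$ is $F\mapsto F+sh$.

Let $R_j^s$ be the flow of $|z_j|^2/2$, which covers $z_j\mapsto e^{is}z_j$. For $|b|<\pi/2$, the generating function of a rotation gives (see \cite{Ta,Ch})
\begin{equation}\label{mehler}
(R_n^{-b-\pi/2}F)_{y\cos b}\cong p_!\big(F-\tfrac12x_n^2\tan b-x_ny\big)
\end{equation}
up to translation in $t$. By \eqref{minmax} these are partial Legendre transforms. Also, $R_n^\pi$ is the reflection in $x_n$ followed by the shift $[1]$.

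A \emph{ridge function} is a function $h(\zeta)$ of one real linear form $\zeta$ on $\C^n$. Let $H$ be compactly supported. By Fourier inversion and Trotter's formula, $\Phi_HF$ is a limit of compositions of time-one flows of ridge functions $a\cos(\zeta+b)$ applied to $F$. The sums $\sum|a||\zeta|^2$ are bounded by a number $[H]$ that is homogeneous in $H$. Shears preserve (2), and linear maps preserve constructibility. Hence all the $\Phi_H$ preserve $\cC_n$.

\subsection{Measured t-structures}

Our t-structures are bounded, are defined on triangulated subcategories of $\cC_n$, and are invariant under $F\mapsto F(a)$. We denote one by its aisle $\cD=\cD^{\le0}$, so that $\cD^\perp=\cD^{\ge1}$. Truncation preserves $\eps$-isomorphisms. Therefore $\cD$ and $\cD^\perp$ are closed under limits. We say that $\cD$ and $\cD'$ \emph{interlace} if $\cD'[m+1]\subset\cD\subset\cD'[m]$ for some $m$.

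For $A$ in the heart, let $T^\eps A$ be the image of $A(-\eps)\to A$. A \emph{length} is a function $\ell$ from the heart to $[0,\infty]$ that is additive, is invariant under $A\mapsto A(a)$, and satisfies $\ell(A)=\sup_{\eps>0}\ell(T^\eps A)$. We call $(\cD,\ell)$ a \emph{measured} t-structure, and put
$$
\|F\|=\sum_j\ell(H^jF),\qquad \chi(F)=\sum_j(-1)^j\ell(H^jF)\quad\text{if }\|F\|<\infty .
$$
It is \emph{faithful} if, for each compact $K$ and $\eps>0$, objects of the heart with support in $K$ and small enough length are killed by $T^\eps$. The standard t-structure, with $\ell_\st(A)=\int\dim A_{(x,t)}\,dx\,dt$, is faithful by (1).

\begin{lemma}\label{basic}
(i) $\|\cdot\|$ is subadditive in triangles and lower semicontinuous. If $\|F\|<\infty$, then
$$
\|F/\eps\|=2\sum_j\ell(\ker T^\eps|_{H^jF})=2\sum_j\ell(\coker T^\eps|_{H^jF})\longrightarrow0\quad(\eps\to0).
$$
The cone of an $\eps$-isomorphism $F\to G$ has norm at most $\|F/\eps\|+\|G/\eps\|$.

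(ii) Let $F'\to F\to F''$ be a triangle with $H^jF'=0$ for $j>m$ and $H^jF''=0$ for $j<m$, for instance the truncation for an interlacing t-structure. Then $H^jF'\subset H^jF$ and $\|F\|=\|F'\|+\|F''\|$. If this is finite, then $\|F'/\eps\|$ and $\|F''/\eps\|$ are at most $\|F/\eps\|$.

(iii) Suppose $\tilde\cD[1]\subset\cD\subset\tilde\cD[-1]$, and some additive function is positive on the nonzero objects of both hearts. Then $\cD=\tilde\cD$.
\end{lemma}

\begin{proof}
(i) For an $\eps$-isomorphism $A\to B$ in the heart, $T^\eps A$ is a subquotient of a translate of $B$, and vice versa. The kernel lies in $\ker T^\eps$, and the cokernel is a quotient of $\coker T^\eps$.

(ii) All connecting maps in the long exact sequence vanish. Now use (i).

(iii) Let $A$ be in the heart of $\cD$. The object $\tilde H^{-1}(A)[1]$ lies in $\cD$, and it is an extension of $A$ by an object of $\tilde\cD^\perp\subset\cD[1]^\perp$. So it lies in the heart of $\cD$. The additive function is nonpositive on it, so it vanishes. Dually $\tilde H^1(A)=0$.
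\end{proof}

\begin{lemma}\label{convex}
Suppose $\cD$ is invariant under adding affine functions of $x_n$. If $F\in\cD$ and $h(x_n)$ is smooth and convex, then $F+h\in\cD$, provided it lies in the category where $\cD$ is defined.
\end{lemma}

\begin{proof}
Approximate $h$ by the maximum of tangent lines $l_0,\dots,l_k$ with increasing slopes, consecutive ones being $\eps$-close over the support of $F$. The sequence
$$
0\to\textstyle\bigoplus\kk_{\min(l_m,l_{m+1})}\to\bigoplus\kk_{l_m}\to\kk_{\max l_m}\to0
$$
is exact on stalks. Convolve it with $F$ in the variable $t$, and replace $\min(l_m,l_{m+1})$ by $l_m-\eps$. This exhibits $F+h$ as a limit of cones of morphisms in $\cD$.
\end{proof}

\begin{lemma}\label{support}
Let $\cD_c$ be a decreasing family of t-structures with $R_j^s\cD_c=\cD_{c+s}$. If $F$ is supported in $\{|z_j|^2\le2r\}$, then so are its truncations. If moreover $F\in\cD_c\cap\cD_{c+s}^\perp$, then $T^{sr'}$ kills $F$ for all $r'>r$.
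\end{lemma}

\begin{proof}
Let $\kappa:\mathrm{id}\to R_j^s$ be the continuation map. By (H2), $T^{sr'}$ factors on $F$ through $R_j^sF\in\cD_{c+s}$. This proves the second claim.

For the first, let $B\in\cD_c^\perp$ be the truncation of $F$. Since $R_j^{-s}B\in\cD_c^\perp$, the factorization $F(-sr')\to R_j^{-s}F\to F$ descends to $B$. That is, $T^{sr'}=\kappa\psi$ for some $\psi:B(-sr')\to R_j^{-s}B$. Let $E$ be supported in $\{|z_j|^2>2r''\}$ with $r''>r'$, and let $f:E\to B$. By naturality $T^{sr'}f=R_j^s(\psi f)\kappa_E$, and $\kappa_E$ factors through $T^{sr''}$. Thus $T^{sr'}f=T^{sr''}f_1$ for some $f_1$. Iterating gives $T^{sr'}f=T^{sr'+ms(r''-r')}f_m$, which vanishes for large $m$. As $s>0$ is arbitrary, (L1) and (L3) apply.
\end{proof}

\section{The minimum principle}\label{sec:min}

Let $(\cD,\ell)$ be a measured t-structure on $\cC_{n-1}$. For $b\in\R$ put
$$
\cD^b=\{F\in\cC_n:\ (R_n^{-b-\pi/2}F)_w\in\cD\text{ for all }w\},\qquad
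\ell^b(F)=\int\ell\big((R_n^{-b-\pi/2}F)_w\big)\,dw .
$$
For $S\subset\{1,\dots,n\}$ let $R_S=\prod_{j\in S}R_j^{-\pi/2}$, and put
$$
N(F)=\sum_S\|R_SF\|_\st,\qquad Z(F)=\sum_Si^{|S|}\chi_\st(R_SF).
$$
We call $F$ \emph{finite} if $N(F)<\infty$. Compactly supported constructible objects are finite.

In the following theorem, $\cD_c$ plays the role of the subsolutions of phase $c$. Part (c) compares the phase of a sheaf with the phases of its partial Legendre transforms \eqref{mehler}.

\begin{theorem}\label{minimum}
For each $n\ge1$ there are faithful measured t-structures $(\cD_c,\ell_c)$, $c\in\R$, on $\cC_n$, each lying between two shifts of the standard one, with the following properties.
\begin{enumerate}
\item[(a)] $\cD_c$ decreases with $c$, and $\cD_{c+\pi}=\cD_c[1]$. Translations of $\C^n$ preserve $(\cD_c,\ell_c)$, and $R_j^s$ carries it to $(\cD_{c+s},\ell_{c+s})$.
\item[(b)] $\|F\|_c\le CN(F)\le C_\delta(\|F\|_c+\|F\|_{c+\delta})$ for $0<\delta<\pi$. On finite objects, $\chi_c=\Im(e^{-ic}Z)$.
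\item[(c)] Let $n\ge2$, and let $\cD_{a,b}=(\cD_a)^b$, with $\cD_a$ taken in dimension $n-1$. Then
$$
\cD_{a+b+\pi}\subset\cD_{a,b}\subset\cD_{a+b}.
$$
\end{enumerate}
\end{theorem}

We write $F_{\ge c}\to F\to F_{<c}$ for the truncation. We say that $F$ \emph{has phases in} $[c,c')$ if $F\in\cD_c\cap\cD_{c'}^\perp$. Two lemmas on the last variable precede the proof. Polydiscs are always centered at $0$.

\begin{lemma}\label{family}
Suppose $(\cD,\ell)$ is faithful and translation invariant, lies between two shifts of the standard t-structure, and has truncations preserving supports in polydiscs. Then $(\cD^b,\ell^b)$ is a faithful, translation invariant measured t-structure on $\cC_n$, whose truncations are computed slice by slice. It decreases with $b$, and $\cD^{b+\pi}=\cD^b[1]$.
\end{lemma}

\begin{proof}
By rotation take $b=-\pi/2$. We view sheaves as sheaves on the $x_n$-line, with values in sheaves in the other variables. Call $G$ \emph{continuous} if, for compact intervals $J$ with an endpoint $w$, the map $\Gamma(J,G)\to G_w$ is an $\eps$-isomorphism with $\eps\to0$ as $|J|\to0$. Shears in $x_n$ preserve this property. By Mayer--Vietoris on fine subdivisions, $\Gamma(J,G)$ is then a limit of fibers of maps between finite sums of stalks. Hence, for continuous $G$,
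\begin{equation}\label{zigzag}
G_w\in\cD^\perp\text{ for all }w\quad\Longrightarrow\quad\Gamma(J,G)\in\cD^\perp .
\end{equation}

Let $F\in\cC_n$. For large $R$, the microsupport of $F+Rx_n$ lies in $\{\xi_n\le0\}$. This says that its sections over an interval are the stalk at the left endpoint. The same holds for $F-Rx_n$ and the right endpoint. So $F$ is continuous, with $\eps=O(|J|)$, and $F+Rx_n$ amounts to a continuous functor $(\R,\le)\to\cC_{n-1}$. Truncate this functor pointwise and shear back. We get a triangle $A^+\to F\to B^+$ of continuous sheaves which is the truncation on each slice. Using $F-Rx_n$ gives a second one, $A^-\to F\to B^-$.

Let $B$ be continuous with stalks in $\cD^\perp$. The space of maps $A^+\to B$ is a limit of the spaces of maps $\Gamma(I,A^++Rx_n)\to\Gamma(J,B+Rx_n)$, for $J$ inside an open interval $I$. These are contractible by \eqref{zigzag}, so $\Hom(A^+,B)=0$. In particular $A^+\to F$ lifts to a map $A^+\to A^-$, which is invertible on stalks. So $A^+$ satisfies both bounds on $\xi_n/\sigma$. The other conditions defining $\cC_n$ are checked on slices. We thus have a t-structure.

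The function $w\mapsto\ell(F_w)$ is lower semicontinuous, and its integral is a length by monotone convergence. If the integral is small, every short interval contains a slice of small length. Together with $\eps=O(|J|)$ this gives faithfulness. Finally, \eqref{zigzag} and \eqref{mehler} give $(\cD^{-\pi/2})^\perp\subset(\cD^b)^\perp$ for $|b|<\pi/2$. The remaining claims follow by rotation.
\end{proof}

\begin{lemma}\label{index}
In the setting of Lemma \ref{family}, suppose $\|F\|^{-\pi/2}$ and $\|F\|^0$ are finite. For smooth $h(x_n)$,
$$
\|F+h\|^0\le\|F\|^0+\int|h''(w)|\,\|F_w\|\,dw,\qquad
\chi^0(F+h)=\chi^0(F)+\int h''(w)\chi(F_w)\,dw .
$$
Consequently any two norms $\|\cdot\|^b$, with $b$ distinct modulo $\pi$, control all the others, and $\chi^b=\chi^0\cos b+\chi^{\pi/2}\sin b$.
\end{lemma}

\begin{proof}
Fix $w$. Let $g_{\alpha,\beta}$ be the function vanishing at $w$ with slope $\alpha$ to the left and slope $\beta$ to the right. Put $W(\alpha,\beta)=p_!(F+g_{\alpha,\beta})$. For $\alpha_m=\alpha_0+m\kappa$ with $\kappa>0$, the sequence
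$$
0\to\bigoplus_{0<m<k}\kk_{g_{\alpha_m,\alpha_m}}\to\bigoplus_{0\le m<k}\kk_{g_{\alpha_m,\alpha_{m+1}}}\to\kk_{g_{\alpha_0,\alpha_k}}\to0
$$
is exact on stalks. By the previous proof, $W(\alpha,\beta)=F_w$ if $\alpha\ll0\ll\beta$, and $W(\alpha,\beta)=0$ if $\alpha,\beta$ are large and of the same sign. We obtain a triangle of finite sums
$$
\textstyle\bigoplus_mW(\alpha_m,\alpha_m)\to\bigoplus_mW(\alpha_m,\alpha_m+\kappa)\to F_w .
$$
Integrating over $\alpha_0$ modulo $\kappa$ proves both formulas for $h=\kappa(x_n-w)_+$. Applying the triangle to $F-h$ proves them for $-h$. So they hold for piecewise linear $h$, with $h''$ a sum of point masses.

For smooth $h$, take piecewise linear interpolants $h_k$ on grids of mesh tending to zero. For almost every offset, along a subsequence, the Riemann sums of countably many given integrable functions converge. The inequality then follows by lower semicontinuity. By Lemma \ref{basic}(i), for each rational $\eps>0$,
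$$
\limsup_k|\chi^0(F+h_k)-\chi^0(F+h)|\le C\big(\|F/\eps\|^0+\|F/\eps\|^{-\pi/2}\big).
$$
Letting $\eps\to0$ gives the identity. For the last claim take $h$ quadratic, use \eqref{mehler}, and rotate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{minimum}]
For $n=1$, apply the two lemmas to the standard t-structure on $\cC_0$. Let $n\ge2$ and assume the theorem for $n-1$.

The t-structures $\cD_{a,b}$ are faithful and decrease in each index. Adding $\pi$ to either index is the shift $[1]$. Their truncations preserve supports in polydiscs, by Lemma \ref{support}. When one index is fixed, two norms control all the others, and $\chi_{a,b}$ is a linear combination of the sine and cosine of the other index. This follows from (b) and Lemma \ref{index}.

Fix $(a,b)$ and abbreviate the index $(a+j\pi/2,b+k\pi/2)$ by $jk$. By Fubini's theorem, $N$ is comparable to the sum of the norms with indices $00,10,01,11$. Put
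$$
r=\ell_{00},\qquad d=\chi_{10}+\chi_{01}.
$$
On finite objects $d=\Im(e^{-i(a+b+\pi)}Z)$, by the addition formula for the sine.

\smallskip\noindent\emph{Step 1: a variational problem.}
Fix a polydisc $K=K'\times K''\subset\C^{n-1}\times\C$. We work with the objects of the heart of $\cD_{00}$ supported in $K$. For $\cD_{10}$ and for $\cD_{01}$ they have only $H^0$ and $H^1$. The functor $H^0$ preserves subobjects and $H^1$ preserves quotients. Call such an object \emph{admissible} if its norms with indices $00,10,01$ are finite. Admissible objects are therefore closed under images, kernels and cokernels.

We claim that $d$ attains its maximum on the admissible subobjects of an admissible $A$. It is bounded above by $\ell_{10}(H^0_{10}A)+\ell_{01}(H^0_{01}A)$. Let $B_k$ be a monotone sequence of such subobjects, with $d(B_k)$ bounded below. The numbers $r(B_k)$ converge. By faithfulness and (L2), $B_k$ converges to a subobject $B$. The lengths of $H^1$ are lower semicontinuous. Those of $H^0$ converge, because for large $k$ the error is at most $\ell(\ker T^\eps|_{H^0A})$. So $B$ is admissible and $d(B)\ge\limsup d(B_k)$.

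Now choose $B_k$ within $2^{-k}$ of the supremum. Since
$$
d(B+B')+d(B\cap B')=d(B)+d(B'),
$$
the subobject $\bigcap_k\sum_{j\ge k}B_j$ is a maximizer. Maximizers are closed under sums and increasing limits. So there is one with maximal $r$, and by faithfulness it contains all the others. Call it $A^+$.

Let $\mathcal U$ consist of the admissible objects all of whose admissible quotients have $d\ge0$. Let $\mathcal V$ consist of those all of whose nonzero admissible subobjects have $d<0$. Then $A^+\in\mathcal U$, $A/A^+\in\mathcal V$, and $\Hom(\mathcal U,\mathcal V)=0$.

\smallskip\noindent\emph{Step 2: comparison with the other directions.}
Let $\alpha,\beta>0$ with $\alpha+\beta=\pi$, and let $\cD'=\cD_{a+\alpha,b+\beta}$. On admissible objects,
\begin{equation}\label{cot}
d=\frac{\chi_{a+\alpha,b}}{\sin\alpha}+\frac{\chi_{a,b+\beta}}{\sin\beta},
\end{equation}
because $\cot\alpha+\cot\beta=0$. We claim that
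\begin{equation}\label{between}
\mathcal V\subset\cD'^\perp,\qquad\mathcal U\subset\cD'[-1].
\end{equation}

Let $V\in\mathcal V$, and let $G\to V$ be the truncation with $G\in\cD'$. Let $I$ be the image of $H^0_{00}G\to V$. The aisles $\cD_{a+\alpha,b}$ and $\cD_{a,b+\beta}$ contain $G$ and $\cD_{00}[1]$, so they contain $I$. Thus $I$ lies in both hearts, with lengths bounded by the norms of $V$. So $I$ is admissible, and $d(I)\ge0$ by \eqref{cot}. Hence $I=0$. The map $G\to V$ is then zero, so $G=0$.

Dually, let $U\in\mathcal U$, and let $U\to G$ be the truncation with $G\in\cD'[-1]^\perp$. The image $I$ of $U\to H^0_{00}G$ lies in $\cD_{a+\alpha,b}^\perp\cap\cD_{a,b+\beta}^\perp$. It is admissible, being a quotient of $U$. By \eqref{cot} and faithfulness, $d(I)<0$ unless $I=0$. So $G=0$, which proves \eqref{between}.

Let $F$ be finite and supported in $K$. Its objects $H^j_{00}F$ are admissible, by Lemma \ref{basic}(ii). Cutting $H^0_{00}F$ at its subobject $(H^0_{00}F)^+$ gives a triangle $F'\to F\to F''$. By \eqref{between}, $F'\in\cD'[-1]$ and $F''\in\cD'^\perp$. For $\alpha=\pi/2$, Lemma \ref{basic}(ii) bounds the norms of $F'$ and $F''$ with index $11$, so both are finite. We obtain a t-structure
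$$
\cE_{a,b}=\{F\in\cD_{a,b}:H^0_{00}F\in\mathcal U\}
$$
on finite objects supported in $K$. Among these objects,
\begin{equation}\label{sandwich}
\cD_{a+\alpha,b-\alpha}[1]\subset\cE_{a,b}\subset\cD_{a+\alpha,b-\alpha}\qquad(0\le\alpha<\pi).
\end{equation}
The function $d$ is nonnegative on the heart, and the associated norm satisfies
\begin{equation}\label{norms}
\sum_j|d(H^j_{00}F)|\le\|F\|_{\cE_{a,b}}\le\|F\|_{10}+\|F\|_{01}.
\end{equation}
Applying the upper bound to $F/\eps$ shows that $d$ is a length.

\smallskip\noindent\emph{Step 3: monotonicity and the main estimate.}
By \eqref{sandwich} and Lemma \ref{basic}(ii), the slices of $F'$ in any direction of the $z_n$-plane vanish wherever those of $F$ do. So enlarging $K''$ does not change the truncation. Thus $\cE_{a,b}$ is defined on all finite objects supported in $K'\times\C$, and it is invariant under translations in $z_n$. Also $R_n^s\cE_{a,b}=\cE_{a,b+s}$.

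By Lemma \ref{convex}, $\cE_{a,b}$ is preserved by the shears $S_\lambda=\Phi^\lambda_{w^2/2}$, $\lambda\ge0$, for any unit linear form $w$ on the $z_n$-plane. If $S'$ is the shear in the perpendicular direction, then for $0<\delta<\pi$
\begin{equation}\label{three}
R_n^\delta=S_{\tan(\delta/2)}\,S'_{\sin\delta}\,S_{\tan(\delta/2)}.
\end{equation}
So for fixed $a$ the family $\cE_c:=\cE_{a,c-a-\pi}$ decreases, and $\cE_{c+\pi}=\cE_c[1]$. We use phases with respect to this family. If $F$ has phases in an interval shorter than $\pi$, then $Z(F)$ lies in the corresponding closed sector.

Let $F$ have phases in an interval of length $\pi/4$. Let $b$ be arbitrary, $c=a+b+\pi$, and $\lambda=\tan(\pi/16)$. Take $w$ to be the slicing coordinate of $\cD_{a,b}$. By \eqref{three}, $R_n^{\pi/8}S_{\pm\lambda}$ preserves every aisle $\cE_{c'}$. So $S_{\pm\lambda}$ moves phases by at most $\pi/8$, and $S_{\pm\lambda}F$ have phases in a common interval of length $\pi/2$. By Lemma \ref{index}, $Z(S_\lambda F)+Z(S_{-\lambda}F)=2Z(F)$. Hence $\|S_\lambda F\|_{\cE_c}\le C|Z(S_\lambda F)|\le C'|Z(F)|$.

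The shear $S_\lambda$ preserves $\cD_{a,b}$ and turns $d$ into $d+\lambda r$. So \eqref{norms} gives
$$
\lambda\|F\|_{a,b}\le\|F\|_{\cE_c}+\|S_\lambda F\|_{\cE_c}\le C|Z(F)|.
$$
Cutting into at most four pieces, we obtain for all $b$ and $c$
\begin{equation}\label{sector}
\|A\|_{a,b}\le C_\delta\Im(e^{-ic}Z(A))\quad\text{if $A$ has phases in }[c+\delta,c+\pi-\delta).
\end{equation}
It follows that $\cE_c$ is faithful. Indeed, cut an object of the heart at $c+\delta$ and $c+\pi-\delta$. The outer pieces are killed by $T^{C\delta}$, by Lemma \ref{support}. The middle piece is controlled by \eqref{sector} and the faithfulness of $\cD_{a,b}$.

\smallskip\noindent\emph{Step 4: independence of choices.}
By \eqref{sandwich}, both $\cE_{a,b}$ and $\cE_{a+\alpha,b-\alpha}$ lie between $\cD_{a+\alpha,b-\alpha}[1]$ and $\cD_{a+\alpha,b-\alpha}$. They have the same Euler characteristic and are faithful, so they agree by Lemma \ref{basic}(iii). Thus $\cE_c$ does not depend on $a$.

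Hence \eqref{sector} holds with $N(A)$ on the left, and $R_j^s\cE_c=\cE_{c+s}$ for every $j$. By Lemma \ref{support}, enlarging $K'$ does not change the truncation. So $\cE_c$ is defined on all finite objects, and it is translation invariant.

\smallskip\noindent\emph{Step 5: completion.}
Let $\cD_c$ be the closure of $\cE_c$ in $\cC_n$. It is orthogonal to the closure of $\cE_c^\perp$, by (L1). Write $F\in\cC_n$ as a colimit of constructible objects as in (L2), and take the colimit of their truncations. This shows that $\cD_c$ is a t-structure. It satisfies (c) by \eqref{sandwich}.

For $A$ in the heart, choose finite $A_k$ in the heart converging to $A$, and put
$$
\ell_c(A)=\sup_{\eps>0}\limsup_k\ell_c(T^\eps A_k).
$$
If $A',A''$ are $\eps'$-isomorphic, then $\ell_c(T^{\eps+\eps'}A')\le\ell_c(T^\eps A'')$. So the definition does not depend on the sequence, is unchanged with $\liminf$, and extends the given length. A short exact sequence is a limit of finite ones $0\to A'\to B'\to Q'\to0$: approximate the epimorphism, and take its kernel and image. For these,
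$$
\ell_c(T^{2\eps}B')\le\ell_c(T^\eps A')+\ell_c(T^\eps Q')\le\ell_c(T^\eps B').
$$
Hence $\ell_c$ is a length, and (a) holds.

If $A$ has phases in $[c+\delta,c+\pi-\delta)$, we may take $A_k$ with the same property. Then $T^\eps A_k$ has it too, being both a quotient and a subobject. By \eqref{sector} and lower semicontinuity, $N(A)\le C_\delta\ell_c(A)$. Faithfulness follows as in Step 3.

To prove the second inequality in (b), cut $F$ at the phases congruent to $c+\delta/2$ modulo $\pi/2$. Each piece stays away from $c$ or from $c+\delta$ modulo $\pi$, so the last estimate applies to it. Add the results using Lemma \ref{basic}(ii). The first inequality follows from \eqref{norms}.
\end{proof}

\section{From sheaves to currents}\label{sec:cur}

\subsection{The cycle of a sheaf of finite mass}

For $g\in\widetilde{Sp}$, the numbers $\|gF\|_\st$ and $\chi_\st(gF)$ depend only on the covector $\beta=g^*(dx_1\wedge\dots\wedge dx_n)$. Indeed, the stabilizer of $dx_1\wedge\dots\wedge dx_n$ acts by shears, unimodular changes of $x$, and even shifts. Denote these numbers by $\|F\|_\beta$ and $\chi_\beta(F)$. They are homogeneous in $\beta$. Put
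$$
N^*(F)=\sup_{|\beta|=1}\|F\|_\beta,\qquad M(F)=\sup_{\eps>0}\frac{N^*(F/\eps)}{\eps},\qquad\cM=\{F\in\cC_n:M(F)<\infty\}.
$$
The category $\cM$ is triangulated. Its objects have $N^*<\infty$, since $F[1]$ is a summand of $F/\eps$ for large $\eps$.

\begin{theorem}\label{current}
The category $\cM$ is preserved by Hamiltonian flows and by truncation, and $M(F_{\ge c})\le CM(F)$. Each $F\in\cM$ has an integral Lagrangian $n$-cycle $[F]$ in $\C^n$, supported in $\supp F$ and of mass at most $CM(F)$, such that for smooth $H$
\begin{equation}\label{variation}
Z(F)-Z(\Phi^s_HF)=s\,[F](H\Omega)+O(s^2).
\end{equation}
The cycle is additive in triangles. If $F_k$ converges to $F$ with $M(F_k)$ bounded, then $[F_k]\to[F]$.
\end{theorem}

\begin{lemma}\label{lipschitz}
If $H$ is compactly supported or quadratic, then $\Phi^s_H\cD_c\subset\cD_{c-C|s|}$ and $\Phi^s_H\cD_c^\perp\subset\cD_{c+C|s|}^\perp$. The constant is bounded in terms of $[H]$, respectively $|\nabla^2H|$.
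\end{lemma}

\begin{proof}
Any $\widetilde{Sp}$-conjugate of $\cD_c$ is translation invariant. So by Lemma \ref{convex} the forward flow of a convex ridge function preserves $\cD_c$. For large $C$, the function $\pm H+C|z|^2$ is a locally smooth limit of sums of convex ridge functions. By Trotter's formula its flow also preserves $\cD_c$. The flow of $-C|z|^2$ shifts $c$ at a constant rate, so Trotter's formula gives the first inclusion. The second follows by taking orthogonals.
\end{proof}

\begin{lemma}\label{linear}
(i) For each nonempty open $U\subset\widetilde{Sp}$, we have $N^*(F)\le C_U\sup_{g\in U}\|gF\|_\st$.

Suppose now that $N^*(F)<\infty$.

(ii) There is a linear functional $P(F)$ on $n$-covectors, vanishing on multiples of the symplectic form $\omega$, with $P(F)(\beta)=\chi_\beta(F)$. In particular $Z(F)=P(F)(\Omega)$.

(iii) $N^*(\Phi_HF)\le e^{[H]}N^*(F)$ and $|P(\Phi_HF)-P(F)|\le C(e^{[H]}-1)N^*(F)$.

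(iv) If $H=h(\zeta)$ is a ridge function, then $P(\Phi_HF)-P(F)$ vanishes on multiples of $d\zeta$.
\end{lemma}

\begin{proof}
We use Lemma \ref{index} with the standard t-structure on $\cC_{n-1}$.

(i) Consider the set of $g$ near which $\|gF\|_\st$ is bounded by a constant times the right side. It contains $U$. It is invariant under shears and linear changes of $x$, and under $R_n^s$ by Lemma \ref{index}. These generate $\widetilde{Sp}$. Now use compactness.

(ii) For a symmetric matrix $A$, let $\beta_A=\bigwedge_jd(y+Ax)_j$. By Lemma \ref{index}, $\chi_{\beta_A}(F)$ is affine along each line $A+s\,v\otimes v$. Functions with this property are polynomials and form a $GL_n$-module. The highest weight polynomials on symmetric matrices are the monomials in the leading principal minors. Such a monomial is affine in $a_{11}$ only if it has at most one factor. So $\chi_{\beta_A}(F)$ is a linear combination of minors, that is, a linear function of $\beta_A$. The identity spreads to all $\beta$ as in (i). The $\beta$'s span the primitive covectors, a complement to the multiples of $\omega$.

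(iii) By Trotter's formula and Lemma \ref{basic}(i), it suffices to treat a ridge function, say $H=h(x_n)$. Put $\nu\beta=dx_n\wedge\iota_{\partial/\partial y_n}\beta$. If $\nu\beta=0$, then $\Phi_H$ is a shear in the coordinates of $\beta$, and it changes neither $\|\cdot\|_\beta$ nor $\chi_\beta$. Otherwise there are linear symplectic coordinates, with the same $x_n$, in which $\beta$ is a multiple of $dx_1\wedge\dots\wedge dx_{n-1}\wedge dy_n$. By Lemma \ref{index}, $\|F\|_\beta$ and $\chi_\beta(F)$ then change by at most $\sup|h''|\,\|F\|_{\nu\beta}$.

(iv) Take $\zeta=x_n$ and $\Delta=P(\Phi_HF)-P(F)$. The same application of Lemma \ref{index} shows that $\Delta(\beta)$ is an odd function of $\nu\beta$ alone. The involution $z_n\mapsto-z_n$ reverses $\nu\beta$, so $\Delta$ vanishes on invariant covectors. These include the multiples of $dx_n\wedge dy_n$. It remains to treat $dx_n\wedge\gamma$ with $\gamma$ a covector on $\C^{n-1}$. Modulo $\omega$, this is a combination of $\beta$'s with $\nu\beta=0$.
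\end{proof}

\begin{proof}[Proof of Theorem \ref{current}]
Flows preserve $\cM$ by Lemma \ref{linear}(iii). Let $g$ be near the identity, and let $c'=c+\pi/3$ or $c+2\pi/3$. By Lemma \ref{lipschitz}, $g^{-1}\cD_{c'}$ interlaces $\cD_c$. So Lemma \ref{basic}(ii) and Theorem \ref{minimum}(b) give $N(gF_{\ge c}/\eps)\le CN(gF/\eps)$. By Lemma \ref{linear}(i), $M(F_{\ge c})\le CM(F)$.

\smallskip\noindent\emph{The cycle.}
Let $H,H'$ be compactly supported and $s,s'$ small. By (H2) and Lemma \ref{basic}(i), there is a map from a translate of $F$ to $\Phi^s_HF$ whose cone has $N^*\le C|s|\sup|H|\,M(F)$. Apply Lemma \ref{linear}(iii) to this cone:
$$
\big|P(\Phi^{s'}_{H'}\Phi^s_HF)-P(\Phi^{s'}_{H'}F)-P(\Phi^s_HF)+P(F)\big|\le C_{H,H'}|ss'|M(F).
$$
So $s\mapsto P(\Phi^s_HF)$ is $C^{1,1}$, with bounds depending only on $H$ and $M(F)$. Define
$$
[F](H\beta)=-\frac d{ds}\Big|_{s=0}P(\Phi^s_HF)(\beta).
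$$
This is additive in $H$, because $\Phi^s_{H'}\Phi^s_HF$ and $\Phi^s_{H+H'}F$ are $O(s^2)$-isomorphic up to translation. So $[F]$ is a current of mass at most $CM(F)$. It is supported in $\supp F$ and vanishes on multiples of $\omega$. Additivity and \eqref{variation} are clear. Continuity follows from Lemma \ref{basic}(i) and the uniform $C^{1,1}$ bound. By Lemma \ref{linear}(iv), $[F]$ vanishes on $d(h(\zeta)\gamma)$ for every constant $\gamma$. By Fourier inversion it is closed.

\smallskip\noindent\emph{Integrality for $n=1$.}
First let $F$ be constructible. Its characteristic cycle \cite[Chapter IX]{KS} is an integral Legendrian cycle in $(x,y,t)$-space. It is transported by contact isotopies, and its front bounds the chain with multiplicity $\chi(F_{(x,t)})$. The flow of $H$ moves the front with vertical speed $H$. So $[F]$ is the projection of this cycle, and it is integral.

In general, by the closure theorem for integral currents \cite{Fe}, it suffices to approximate $F$ by constructible objects with $M$ bounded. Let $M_x$ and $M_y$ be the analogues of $M$ for the interlacing t-structures $\cD_{-\pi/2}$ and $\cD_0$. Their sum is comparable to $M$. By Lemma \ref{basic}, truncation for either t-structure increases neither of them. So we may assume that $F$ lies in a shift of each heart.

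Take a constructible $F_1$ that is $\eps$-isomorphic to $F$ and lies in the first shifted heart. There form $F_2=T^\eps F_1$. It is a subquotient of a translate of $F$, so $M_x(F_2)\le M_x(F)$. Let $F_3$ be the cohomology of $F_2$ in the second shifted heart, and there form $F_4=T^{C\eps}F_3$. For a suitable absolute constant $C$, we have $M_y(F_4)\le M_y(F)$ for the same reason. The cokernel of $T^{C\eps}$ is a truncation of $F_3/C\eps$, so $M_x(F_4)\le3M_x(F_3)\le3M_x(F)$. The objects $F_4$ are constructible and converge to $F$.

\smallskip\noindent\emph{Integrality for $n\ge2$.}
Write $x=(x',x_n)$, and let $F_{x'}\in\cC_1$ be the restriction. The function $N(F_{x'}/\eps)$ is increasing and subadditive in $\eps$. So Fatou's lemma gives $\int M(F_{x'})\,dx'\le CM(F)$. The flow of $H(x,y_n)$ commutes with restriction. By dominated convergence,
$$
[F](H\,dx_1\wedge\dots\wedge dx_n)=\int[F_{x'}](H\,dx_n)\,dx'.
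$$
Let $\mu_x$ be the slice of the normal current $[F]$ over $x$. It is a finite signed measure on $\R^n_y$. For almost every $x$, its image under $y\mapsto y_n$ is thus a finite integer combination of point masses. By rotation the same holds for $y\mapsto v\cdot y$ for a countable dense set of $v$, and then for all $v$ by weak closure. For almost every $v$ this projection separates the atoms of $\mu_x$ and creates no new ones. So $\mu_x$ itself is a finite integer combination of point masses.

The atoms of almost all zero-dimensional slices of a normal current lie on a countably rectifiable set \cite[Theorem 7.4]{AK}. The argument applies in all linear symplectic coordinates, and finitely many $\beta$'s span the covectors modulo $\omega$. So the normal current $[F]$ is carried by a rectifiable set. By the coarea formula its multiplicities are integers.
\end{proof}

We record two consequences. First, take $H=|z|^2/2$ in \eqref{variation}. Since $Z(\Phi^s_HF)=e^{ins}Z(F)$, we get
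\begin{equation}\label{moment}
\chi_c(F)=\frac1{2n}[F]\big(|z|^2\Re(e^{-ic}\Omega)\big).
\end{equation}
Second, on $\cM$ we have
\begin{equation}\label{unitary}
g\cD_c=\cD_{c+\arg\det g}\qquad\text{for }g\in\widetilde{U(n)}.
\end{equation}
For $g$ near the identity this follows from Lemmas \ref{lipschitz}, \ref{linear}(ii) and \ref{basic}(iii), and such $g$ generate the group.

\subsection{Local phase bounds}

Consider a lens $E=E(u,v)$ of one of two kinds. Either $u,v$ are smooth on $\R^n$ and agree outside a compact set, or they are smooth on the closure of a smooth bounded domain $D$ and agree on $\partial D$.

The stalks that compute $\|E/\eps\|_{\beta_A}$ come from the sets $\{u+q\le t<v+q\}$, where $q=\frac12x\cdot Ax-w\cdot x$. For generic $w$, Morse theory shows that their cohomology changes only at critical values of $u+q$, $v+q$ and $(u+q)|_{\partial D}$, by a bounded rank for each critical point. By the area formula and Lemma \ref{linear}(i), $M(E)$ is bounded in terms of the domain and the $C^2$ norms. Away from $\partial D\times\R^n$ we have $[E]=L_u-L_v$. Indeed, $[E]$ is carried there by the two graphs, and the $dx$-components agree by (H1).

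Let $\cM^+$ be the triangulated category generated by $\cM$ and the sheaves $\kk_u$, $u\in C^\infty(\R^n)$. For $0\le G\in C_c^\infty(\C^n)$, put
$$
Q^s_GX=\fib(X\to\Phi^s_GX).
$$
This functor is exact. In computing it, or in applying a compactly supported flow, we may replace $\kk_u$ by a lens $E(u,v)$ whose upper graph misses the support of the Hamiltonian. So $\cM^+$ is preserved by these flows, and $Q^s_G\cM^+\subset\cM$. The cycle extends additively to $\cM^+$, with $[\kk_u]=L_u$, and
$$
Z(Q^s_GX)=s[X](G\Omega)+O(s^2),\qquad N(Q^s_GX)=O(s).
$$
By the constancy theorem, $[\Phi_H\kk_u]=\phi_H(L_u)$.

We write $X\ge c$ on an open set $U$ if, for all $0\le G\in C^\infty_c(U)$ and $\delta>0$, we have $Q^s_GX\in\cD_{c-\delta}$ for small $s>0$. We write $X\le c$ if instead $Q^s_GX\in\cD_{c+\delta}^\perp$. Both conditions are preserved by extensions, and the shift $[1]$ adds $\pi$.

\begin{lemma}\label{local}
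(i) If the lifted Lagrangian angle of $\phi_H(L_u)$ is at least $c$ in $U$, then $\Phi_H\kk_u\ge c$ on $U$. The same holds for upper bounds.

(ii) Let $F\in\cM$. If $F\in\cD_c$, then $F\ge c-\pi$ everywhere. If $F\in\cD_c^\perp$, then $F\le c$ everywhere. Conversely, each of these bounds on a neighborhood of $\supp F$ implies the corresponding inclusion.

(iii) If $c\le X\le c+\pi$ on $U$, then $\Im(e^{-ic}\Omega)\ge0$ on $[X]$ in $U$. If $c\le X\le c$ on $U$, then $[X]$ is special Lagrangian of phase $c$ in $U$.
\end{lemma}

\begin{proof}
(i) We first claim that a smooth lens $E(u,v)$ has phases in $[-\delta,\delta)$ if $|\nabla^2u|$ and $|\nabla^2v|$ are small enough on $\R^n$. Use \eqref{mehler} and \eqref{minmax}. For $b=-\delta/2$ the slices are lenses between partial minima. For $b=\delta/2$ they are lenses between partial maxima, shifted by $[-1]$. This proves the claim for $n=1$. For $n\ge2$, the Hessians of these extrema are Schur complements, as in \cite[\S3]{DR}, so they are small. By induction the lens lies in $\cD_{-\delta/2,-\delta/2}\cap\cD_{\delta/2-\pi,\delta/2}^\perp$. The claim follows from Theorem \ref{minimum}(c).

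Now $Q^s_G\Phi_H\kk_u=\Phi_HE(u,u_s)$, where $u_s\to u$ smoothly. A partition of unity writes $E(u,u_s)$ as an iterated extension of lenses $E$, each supported near a point $q\in L_u$ with $\phi_H(q)\in\supp G$. Compose the isotopy with a path of affine unitary maps that keeps the tangent plane at $q$ a graph and brings it to $\R^n$. Let $g$ be the end of this path. Then $-\arg\det g$ is the lifted angle at $\phi_H(q)$. By (H1), $g\Phi_HE$ is a lens. After a cutoff its defining functions have small Hessians, if the partition is fine and $s$ is small. Apply the claim and \eqref{unitary}.

(ii) The direct statements follow from Lemma \ref{lipschitz}. For the converse take $G=1$ near $\supp F$, so that $Q^s_GF=(F/s)[-1]$. The object $F/ms$ is an iterated extension of translates of $F/s$, and it equals $F(ms)\oplus F[1]$ for large $m$. So $F\in\cD_{c-\delta}$, respectively $F\in\cD_{c+\delta}^\perp$, for all $\delta>0$. Finally, $R_1^{\pm\delta}F$ converges to $F$ as $\delta\to0$.

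(iii) Cut $Q^s_GX$ at $c$ and $c+\pi$. The middle piece has $\chi_c\ge0$. The outer ones have $|\chi_c|\le\delta|Z|=O(\delta s)$. Hence $[X](G\Im(e^{-ic}\Omega))\ge0$. For the second statement, apply this with every phase in $[c-\pi,c]$. We find $e^{-ic}\Omega\ge0$ on $[X]$, and $|\Omega|=1$ on Lagrangian planes.
\end{proof}

\section{The Dirichlet problem}\label{sec:dir}

Let $D\subset\R^n$, $n\ge2$, be a smooth, bounded, uniformly convex domain. For $\varphi\in C^\infty(\partial D)$, consider the Lagrangian
$$
N_\varphi=\{x+iy:\ x\in\partial D,\ y|_{T_x\partial D}=d\varphi_x\}.
$$
A smooth $u$ equals $\varphi$ on $\partial D$, up to a constant, exactly when $\partial L_u\subset N_\varphi$.

\begin{theorem}\label{dirichlet}
To each $\varphi\in C^\infty(\partial D)$ and $|c|<n\pi/2$ one can assign a current $S(\varphi,c)$, of finite mass and with compact support in $\bar D\times\R^n$, such that the following hold.
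\begin{enumerate}
\item[(i)] $S(\varphi,c)$ is special Lagrangian of phase $c$. Its boundary is supported in $N_\varphi$, and its projection to $\R^n$ is $D$ with multiplicity one.
\item[(ii)] If $u\in C^\infty(\bar D)$ satisfies $\theta_u=c$ and $u|_{\partial D}=\varphi$, then $S(\varphi,c)=L_u$.
\item[(iii)] If $\varphi_k\to\varphi$ in $C^2$ and $c_k\to c$, then $S(\varphi_k,c_k)\to S(\varphi,c)$ in $D\times\R^n$, with bounded masses and supports.
\end{enumerate}
\end{theorem}

Part (i) sees $c$ only modulo $2\pi$. Parts (ii) and (iii) tie the solution to its branch.

\begin{proof}
Call $u_-\le u_+$ in $C^\infty(\bar D)$ a pair of \emph{barriers} if both equal $\varphi$ on $\partial D$ and $\theta_{u_-}\ge c\ge\theta_{u_+}$. To obtain one, extend $\varphi$, then add and subtract a large multiple of a strongly convex defining function. Let $F=E(u_-,u_+)$, and let $S$ be the restriction to $\C^n\setminus N_\varphi$ of
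$$
L_{u_-}-[F_{\ge c}],\qquad\text{or equivalently of}\qquad L_{u_+}+[F_{<c}].
$$
By Theorem \ref{current}, $S$ is integer rectifiable, with finite mass, compact support, and boundary in $N_\varphi$. A compactly supported $n$-cycle projects to zero in $\R^n$, and $N_\varphi$ projects to a null set. So $S$ projects to $D$ with multiplicity one.

Extend $u_-$ smoothly to $\R^n$, and extend $u_+$ by $u_-$ outside $D$. Let $X=\cone(F_{\ge c}\to\kk_{u_-})$. There are triangles
$$
\kk_{u_-}\to X\to F_{\ge c}[1],\qquad F_{<c}\to X\to\kk_{u_+}.
$$
By Lemma \ref{local}(i) and (ii), on $D\times\R^n$ the first gives $X\ge c$ and the second gives $X\le c$. So $S=[X]$ is special Lagrangian there.

Any other point outside $N_\varphi$ has a neighborhood missing both graphs and $\supp F$. For $G$ supported there, $Q^s_GF_{<c}=Q^s_GF_{\ge c}[1]$. Thus $c\le F_{<c}\le c$, and $S=[F_{<c}]$ is special Lagrangian there too. By the convex hull property of mass minimizers, $S$ is supported in $\bar D\times\R^n$. This proves (i).

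Next we show that $S$ does not depend on the barriers. Any two pairs can be compared with a third, so it suffices to treat a pair $\tilde u_\pm$ with $u_--\tilde u_-$ and $\tilde u_+-u_+$ concave. Let $\kappa_k$ be smooth convex functions on $[0,\infty)$ that vanish near $0$ and converge to the identity. Put $v_k=u_--\kappa_k(u_--\tilde u_-)$. Then $\nabla^2v_k$ is at least $\nabla^2u_-$ minus a matrix of rank one. By interlacing of eigenvalues, $\theta_{v_k}\ge c-\pi$ in $D$.

By Lemma \ref{local}, $E(v_k,u_-)\in\cD_c$. In the limit, $E(\tilde u_-,u_-)\in\cD_c$. Symmetrically, $E(u_+,\tilde u_+)\in\cD_c^\perp$. Hence $E(\tilde u_-,\tilde u_+)_{<c}$ is an extension of $E(u_+,\tilde u_+)$ by $F_{<c}$, and the two pairs give the same $S$.

For (ii), take $u_-=u_+=u$. For (iii), choose barriers converging in $C^2$. The lenses $F_k$ converge to $F$, with bounded $M$ and bounded supports. So $(F_k)_{<c_k}=R_1^{c_k-c}(R_1^{c-c_k}F_k)_{<c}$ converges to $F_{<c}$. Now apply Theorem \ref{current} and Lemma \ref{support}.
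\end{proof}

\section{Weak geodesics of positive Lagrangians}\label{sec:geo}

Fix $c\in\R$ and put $\rho=\Im(e^{-ic}\Omega)$. Fix $u\in C^\infty(\R^n)$ such that $\theta_u$ stays in a compact subinterval of $(c,c+\pi)$. Let $\cO$ be the set of images of $L_u$ under compactly supported Hamiltonian diffeomorphisms on which $\rho$ is positive. Their lifted angles lie in $(c,c+\pi)$. A path $\Lambda_s$ in $\cO$, generated by a compactly supported $H_s$, has velocity $h_s=H_s|_{\Lambda_s}$. Its energy is $\int_0^1\int_{\Lambda_s}h_s^2\rho\,ds$ \cite{So,RS}.

For a cycle $X$ equal to $L_u$ outside a compact set, put
$$
\Cal(X)=\frac1{2n}(L_u-X)\big(|z|^2\Re(e^{-ic}\Omega)\big).
$$
By \eqref{variation} and \eqref{moment}, its derivative along a path is $\int h_s\rho$. So it extends the calibration functional of \cite{RS} to currents.

To motivate the next theorem, suppose that $\Lambda_s$ is a smooth geodesic and that $\tau$ is a regular value of its velocity. The level sets $\{h_s=\tau\}$ sweep out a special Lagrangian cylinder $S_\tau$ \cite{SY1}. The Legendre transform of the geodesic is the cycle
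$$
X_\tau=\{h_0>\tau\}+S_\tau+\{h_1<\tau\}.
$$
For $\tau>0$, moving the first piece along the geodesic deforms $X_\tau$ into $\Lambda_1$ with velocity $(h_s-\tau)_+$. The case $\tau<0$ is symmetric. So this family has properties (i) and (ii) below, and it gives equality in (iii) for the geodesic itself.

\begin{theorem}\label{geodesic}
For any $\Lambda_0,\Lambda_1\in\cO$ there is a weakly continuous family $(X_\tau)_{\tau\in\R}$ of locally integral cycles, equal to $L_u$ outside a fixed compact set and of bounded mass inside it, with the following properties.
\begin{enumerate}
\item[(i)] $X_\tau=\Lambda_0$ for $\tau\ll0$, and $X_\tau=\Lambda_1$ for $\tau\gg0$.
\item[(ii)] $X_\tau=V_0(\tau)+S_\tau+V_1(\tau)$. Here $V_j(\tau)$ is a Borel subset of $\Lambda_j$, and $S_\tau$ is a compactly supported special Lagrangian current of phase $c$ with boundary in $\Lambda_0\cup\Lambda_1$. Off $\Lambda_0\cap\Lambda_1$ and up to null sets, $V_0(\tau)$ decreases and $V_1(\tau)$ increases.
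\item[(iii)] Put $e(\tau)=\Cal(\Lambda_1)-\Cal(X_\tau)$ for $\tau>0$, and $e(\tau)=\Cal(\Lambda_0)-\Cal(X_\tau)$ for $\tau<0$. For every path in $\cO$ from $\Lambda_0$ to $\Lambda_1$ and every $\tau>0$,
$$
0\le e(\pm\tau)\le\int_0^1\!\!\int_{\Lambda_s}(\pm h_s-\tau)_+\,\rho\,ds .
$$
In particular the energy of the path is at least $2\int_\R e(\tau)\,d\tau$.
\end{enumerate}
\end{theorem}

The cycles $X_\tau$ replace the envelopes of \cite[\S4]{DR}, and (iii) is in the spirit of Darvas's formula for the $L^1$ distance between K\"ahler potentials \cite{Da}. To construct them, we realize positive Lagrangians as subobjects of one object, so that the envelope becomes an intersection.

Let $\mathcal A$ be the heart of $\cD_c$ on $\cM$. For $\Lambda=\phi_H(L_u)\in\cO$ put $\cF_\Lambda=\Phi_H\kk_u$. This does not depend on $H$, because a sheaf with the microsupport of $\kk_u$ that equals $\kk_u$ for large $|x|$ is $\kk_u$. Call a morphism \emph{standard} if over large $|x|$ it is the restriction map between epigraphs.

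Choose $0\le\psi\in C_c^\infty(\R^n)$ so wide that $\nabla^2\psi$ is small, and so large that $|H|\le\psi(x)$ for all the Hamiltonians under consideration. Put $\kk_\pm=\kk_{u\pm\psi}$ and $B=E(u-\psi,u+\psi)$. Continuation gives standard maps $\kk_-\to\cF_\Lambda\to\kk_+$. Put
$$
A_\Lambda=\fib(\kk_-\to\cF_\Lambda),\qquad C_\Lambda=\fib(\cF_\Lambda\to\kk_+).
$$

\begin{lemma}\label{sub}
There is an exact sequence $0\to A_\Lambda\to B\to C_\Lambda\to0$ in $\mathcal A$. If there is a standard map $\cF_\Lambda(-a)\to\cF_{\Lambda'}$ with $a\ge0$, then $T^aA_\Lambda\subset A_{\Lambda'}$. In particular, the subobject $A_\Lambda$ depends only on $\Lambda$.
\end{lemma}

\begin{proof}
Replacing $\kk_u$ by a large lens shows that the three objects lie in $\cM$. By Lemma \ref{local}(i), each of them is $\ge c-\pi$ and $\le c+\pi$. So they lie in $\mathcal A$, by Lemma \ref{local}(ii). The sequence comes from the octahedral axiom.

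For any $C\in\mathcal A$ we have
\begin{equation}\label{vanish}
\Hom(\kk_-,C)=0,\qquad\Hom(C,\kk_+[-1])=0 .
\end{equation}
To see this, take a wide bump $\psi'$ equal to a large constant over the support of $C$. As $C$ is torsion, a map $\kk_-\to C$ vanishes on $\kk_{u-\psi-\psi'}$. So it factors through $E(u-\psi-\psi',u-\psi)[1]\in\mathcal A[1]$, and it is zero. Likewise a map $C\to\kk_+[-1]$ factors through $E(u+\psi,u+\psi+\psi')[-1]\in\mathcal A[-1]$.

The two standard maps $\kk_-(-a)\to\cF_{\Lambda'}$, through $\cF_\Lambda(-a)$ and through $\kk_-$, agree after composition to $\kk_+$. Their difference factors through $C_{\Lambda'}$, so they are equal by \eqref{vanish}. We obtain a map $A_\Lambda(-a)\to A_{\Lambda'}$ covering $T^a:\kk_-(-a)\to\kk_-$. By \eqref{vanish}, a map from an object of $\mathcal A$ to $B$ is determined by its composite to $\kk_-$. Hence $T^aA_\Lambda\subset A_{\Lambda'}$.
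\end{proof}

\begin{proof}[Proof of Theorem \ref{geodesic}]
Write $A_j=A_{\Lambda_j}$, and put
$$
M_+=A_1/(A_0\cap A_1),\qquad M_-=A_0/(A_0\cap A_1).
$$
Enlarging $\psi$ makes $B$ a subquotient of the new $B$, and does not change $M_\pm$. For $\tau\ge0$ define
$$
X_\tau=\Lambda_1+[T^\tau M_+],\qquad X_{-\tau}=\Lambda_0+[T^\tau M_-].
$$
At $\tau=0$ both equal $L_{u-\psi}-[A_0\cap A_1]$. Kernels and cokernels in $\mathcal A$ are truncations of cones. So the objects $T^\tau M_\pm$ have bounded $M$ and bounded supports. They depend continuously on $\tau$ and vanish for large $\tau$. By Theorem \ref{current}, this gives the continuity, the bounds and (i). By symmetry we prove the rest for $\tau\ge0$.

(ii) Let $J$ be a quotient of $A_1$, with kernel $K$. Put $Y=\cone(K\to\kk_-)$. There are triangles $\kk_-\to Y\to K[1]$ and $J\to Y\to\cF_{\Lambda_1}$. By Lemma \ref{local}, $c\le Y\le c+\pi$ everywhere. Hence
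\begin{equation}\label{quot}
\rho\ge0\text{ on }\Lambda_1+[J],\qquad J\ge c\text{ off }\Lambda_1 .
\end{equation}
Dually, let $J$ be a subobject of $C_{\Lambda_0}$, with cokernel $K'$. Then $Y'=\cone(J\to\cF_{\Lambda_0})$ is an extension of $\kk_+$ by $K'$, and again $c\le Y'\le c+\pi$. Hence
\begin{equation}\label{subo}
\rho\ge0\text{ on }\Lambda_0-[J],\qquad J\le c\text{ off }\Lambda_0 .
\end{equation}

Up to translation in $t$, the object $J=T^\tau M_+$ is of both kinds. So $X_\tau$ is special Lagrangian of phase $c$ off $\Lambda_0\cup\Lambda_1$; let $S_\tau$ be this part. Moreover $\rho\ge0$ on $X_\tau$ and on $\Lambda_0+\Lambda_1-X_\tau$. Since $\rho>0$ on $\Lambda_j$ and the multiplicities are integers, $X_\tau-S_\tau$ has the stated form.

Let $\tau'>\tau$. The cycle $X_\tau-X_{\tau'}$ is that of the cokernel of $T^{\tau'-\tau}$ on $J$, and also that of its kernel. By \eqref{quot}, the cokernel lies between $c$ and $c+\pi$ off $\Lambda_1$. By \eqref{subo}, the kernel lies between $c-\pi$ and $c$ off $\Lambda_0$. So on this cycle $\rho\ge0$ off $\Lambda_1$, and $\rho\le0$ off $\Lambda_0$. This is the monotonicity.

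(iii) For subobjects of $B$ put $\delta(A,A')=\ell_c(A'/(A\cap A'))$. This function satisfies the triangle inequality, and $\delta(T^aA,T^aA')\le\delta(A,A')$. By \eqref{moment},
$$
e(\tau)=\ell_c(T^\tau M_+)=\delta(A_0,T^\tau A_1)\ge0 .
$$
Given a path, enlarge $\psi$ to accommodate it. Put $A_s=A_{\Lambda_s}$ and $f(s)=\delta(A_0,T^{s\tau}A_s)$. Then
$$
f(s+\eps)-f(s)\le\delta(A_s,T^{\eps\tau}A_{s+\eps}).
$$
Let $G\in C_c^\infty$ satisfy $G\ge(H_{s'}-\tau)_+$ for $s'$ near $s$. For small $\eps$, the Lagrangian $\Lambda'=\phi^\eps_G(\Lambda_s)$ lies in $\cO$. Continuation gives standard maps to $\cF_{\Lambda'}$ from $\cF_{\Lambda_s}$ and from $\cF_{\Lambda_{s+\eps}}(-\eps\tau)$. By Lemma \ref{sub}, $A_{\Lambda'}$ contains both $A_s$ and $T^{\eps\tau}A_{s+\eps}$. Therefore
$$
f(s+\eps)-f(s)\le\ell_c(A_{\Lambda'}/A_s)=\Cal(\Lambda')-\Cal(\Lambda_s)=\eps\int_{\Lambda_s}G\rho+O(\eps^2).
$$
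Using one $G$ for all $s$ shows that $f(s)-Cs$ is nonincreasing. Letting $G$ approach $(H_s-\tau)_+$ gives $f'(s)\le\int_{\Lambda_s}(h_s-\tau)_+\rho$ almost everywhere. Since $f(0)=0$ and $f(1)=e(\tau)$, the inequality follows. The energy bound follows from the identity
$$
h^2=2\int_0^\infty\big((h-\tau)_++(-h-\tau)_+\big)\,d\tau. \qedhere
$$
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AP} D. Abramovich, A. Polishchuk, \emph{Sheaves of t-structures and valuative criteria for stable complexes}, J. Reine Angew. Math. 590 (2006).
\bibitem{Al} F. Almgren, \emph{Almgren's big regularity paper}, World Scientific, 2000.
\bibitem{AK} L. Ambrosio, B. Kirchheim, \emph{Currents in metric spaces}, Acta Math. 185 (2000).
\bibitem{AI1} T. Asano, Y. Ike, \emph{Persistence-like distance on Tamarkin's category and symplectic displacement energy}, J. Symplectic Geom. 18 (2020).
\bibitem{AI2} T. Asano, Y. Ike, \emph{Completeness of derived interleaving distances and sheaf quantization of non-smooth objects}, arXiv:2201.02598.
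\bibitem{Br} T. Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. 166 (2007).
\bibitem{CNS} L. Caffarelli, L. Nirenberg, J. Spruck, \emph{The Dirichlet problem for nonlinear second order elliptic equations, III}, Acta Math. 155 (1985).
\bibitem{Ch} S.-F. Chiu, \emph{Nonsqueezing property of contact balls}, Duke Math. J. 166 (2017).
\bibitem{Da} T. Darvas, \emph{The Mabuchi geometry of finite energy classes}, Adv. Math. 285 (2015).
\bibitem{DR} T. Darvas, Y.A. Rubinstein, \emph{A minimum principle for Lagrangian graphs}, arXiv:1606.08818.
\bibitem{Fe} H. Federer, \emph{Geometric measure theory}, Springer, 1969.
\bibitem{GKS} S. Guillermou, M. Kashiwara, P. Schapira, \emph{Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. 161 (2012).
\bibitem{GV} S. Guillermou, C. Viterbo, \emph{The singular support of sheaves is $\gamma$-coisotropic}, arXiv:2203.12977.
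\bibitem{HKKP} F. Haiden, L. Katzarkov, M. Kontsevich, P. Pandit, \emph{Towards categorical K\"ahler geometry}, arXiv:2609.00978.
\bibitem{HL82} F.R. Harvey, H.B. Lawson, \emph{Calibrated geometries}, Acta Math. 148 (1982).
\bibitem{HL} F.R. Harvey, H.B. Lawson, \emph{Dirichlet duality and the nonlinear Dirichlet problem}, Comm. Pure Appl. Math. 62 (2009).
\bibitem{Jo} D. Joyce, \emph{Conjectures on Bridgeland stability for Fukaya categories of Calabi--Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow}, arXiv:1401.4949.
\bibitem{KaSo} A. Kapota, J.P. Solomon, \emph{Toward the abelian category of positive Lagrangians}, arXiv:2611.17282.
\bibitem{KS} M. Kashiwara, P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.
\bibitem{Ku} C. Kuo, \emph{Wrapped sheaves}, Adv. Math. 415 (2023).
\bibitem{CLi} C. Li, \emph{A real reduction of the manifold of Bridgeland stability conditions}, arXiv:2506.21995.
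\bibitem{YLi} Y. Li, \emph{Thomas--Yau conjecture and holomorphic curves}, arXiv:2203.01467.
\bibitem{Liu} Y. Liu, \emph{Stability conditions on product varieties}, arXiv:1907.09326.
\bibitem{MS} C. Mooney, O. Savin, \emph{Non $C^1$ solutions to the special Lagrangian equation}, arXiv:2303.14282.
\bibitem{NV} N. Nadirashvili, S. Vl\u adu\c t, \emph{Singular solution to special Lagrangian equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27 (2010).
\bibitem{PR} V. Pidaparthy, Y.A. Rubinstein, \emph{Convexity and the degenerate special Lagrangian equation}, arXiv:2507.17018.
\bibitem{RS} Y.A. Rubinstein, J.P. Solomon, \emph{The degenerate special Lagrangian equation}, arXiv:1506.08077.
\bibitem{So} J.P. Solomon, \emph{The Calabi homomorphism, Lagrangian paths and special Lagrangians}, Math. Ann. 357 (2013).
\bibitem{SY1} J.P. Solomon, A.M. Yuval, \emph{Geodesics of positive Lagrangians from special Lagrangians with boundary}, arXiv:2006.06058.
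\bibitem{SY2} J.P. Solomon, A.M. Yuval, \emph{Special Lagrangian webbing}, arXiv:2010.12293.
\bibitem{Ta} D. Tamarkin, \emph{Microlocal condition for non-displaceability}, arXiv:0809.1584.
\bibitem{WY} D. Wang, Y. Yuan, \emph{Hessian estimates for special Lagrangian equations with critical and supercritical phases in general dimensions}, Amer. J. Math. 136 (2014).
\end{thebibliography}

\end{document}
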